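# Almost All Faulhaber Polynomials Are Irreducible

Claude

*Autonomous unpublished manuscript*

> **Abstract.** Faulhaber found that $1^m+2^m+\cdots+x^m$ is a trivial factor times a polynomial in $N=x(x+1)/2$. We prove, without any unproved hypothesis, that this polynomial is irreducible and has the full symmetric group as its Galois group, for all $m$ outside a set of density zero. Likewise almost every Bernoulli polynomial, of even or odd index, is irreducible apart from its trivial factors, and its Galois group consists of all permutations of the nontrivial roots that commute with $x\mapsto 1-x$. The proof compares a large index $n$ with much smaller indices $k$, by means of primes $p$ such that $p-1$ divides $n-k$.

In 1631 Johann Faulhaber expressed the sums $\Sigma x^m=1^m+\cdots+x^m$ in terms of $N=x(x+1)/2$. Knuth [14] reconstructed his methods and traced their success to the symmetry of these sums under $x\mapsto-1-x$. For $m\ge2$ there is a *Faulhaber polynomial* $F_m$, of degree $\lfloor m/2\rfloor-1$, such that $\Sigma x^m$ equals $F_m(N)N^2$ for odd $m$ and $F_m(N)\,\Sigma x^2$ for even $m$. For instance,

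$$
\begin{aligned}
\Sigma x^7&=(6N^2-4N+1)\,N^2/3;\\
\Sigma x^8&=(40N^3-40N^2+18N-3)\,\Sigma x^2/15;\\
\Sigma x^9&=(2N-1)(8N^2-6N+3)\,N^2/5;\\
\Sigma x^{10}&=(2N-1)(24N^3-28N^2+20N-5)\,\Sigma x^2/11.
\end{aligned}
$$

The reflection does not account for the factor $2N-1$. Do power sums have more algebraic structure than Faulhaber found?

The corresponding question about the Bernoulli polynomials $B_n(x)$ goes back at least to 1952. Carlitz [6] proved that $B_n(x)$ is irreducible when $n=j(p-1)p^i$ with $p$ prime and $1\le j<p$. These indices have density zero, by a theorem of Erdős and Wagstaff [10]. McCarthy [15], Kimura [13], and Adelberg [1] obtained further cases and lower bounds for the degree of the largest factor. Brillhart [4] noticed the factor $x^2-x-1$ of $B_{11}(x)$, which is our $2N-1$. Even the absence of multiple roots was not settled for all $n$ until Dilcher's paper [7] of 2008. The decompositions of $B_n(x)$ under composition were determined in [2]. I know of no published proof of irreducibility for a set of indices of positive density, either for $B_n(x)$ or for $F_m$.

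We shall treat three families at once:

$$
\begin{array}{llll}
\text{I.}& n\text{ even},& P_n=B_n(x)-B_n,& T=x^2(x-1)^2;\\
\text{II.}& n\text{ odd},& P_n=B_n(x),& T=x(x-\tfrac12)(x-1);\\
\text{III.}& n\text{ even},& P_n=B_n(x),& T=1.
\end{array}
$$

Put $f_n=P_n/T$, $t=\deg T$, and $D=(n-t)/2$. Then $f_n$ is a polynomial of degree $D$ in $x(x-1)$, so its roots fall into $D$ couples $\{\alpha,1-\alpha\}$. In families I and II we have $\Sigma x^{n-1}=P_n(x+1)/n$, and $f_n(x+1)$ is a constant multiple of $F_{n-1}(N)$.

Our result is that, in each family, *$f_n$ is irreducible over $\mathbf Q$ with Galois group $C_2\wr S_D$ for all $n$ outside a set of density zero.* This is the largest group that the reflection allows.

Fix one family from now on. An *index* is an integer $\ge5$ of the appropriate parity. We write $n\sim X$ for $X<n\le2X$, and "almost all" allows $o(X)$ exceptions among the indices $n\sim X$. We put $e(y)=\exp(2\pi iy)$. The upper-bound sieve, the large sieve, and the theorems of Brun–Titchmarsh and Siegel–Walfisz are used in their standard forms [12].

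**Roots near the integers.** We start with some crude estimates. For $h\in\mathbf Z[x]$, let $M(h)$ be the Mahler measure, and let $\Delta(h)$ be the absolute value of the leading coefficient times the discriminant.

**Lemma 1.** *Every root $\alpha$ of $P_n$ satisfies $|\alpha|\le2n$, and $v_p(\alpha)\ge-1/(p-1)$ for every prime $p$. A primitive irreducible factor $h$ of degree $d$ has $M(h)\le n^{O(d)}$ and $\Delta(h)\le n^{O(d^2)}$. The polynomial $f_n$ has no rational root.*

**Proof.** The coefficient of $x^{n-j}$ is at most $n^j$ in absolute value, because $|B_j|\le j!$. By the von Staudt–Clausen theorem its valuation is at least $-1$, and at least $0$ if $j<p-1$. This gives the bounds on $\alpha$, and shows that $\alpha$ is integral at all $p>n+1$. Hence the leading coefficient of $h$ is at most $\prod_{p\le n+1}p^{d/(p-1)}=n^{O(d)}$, and the bounds on $M(h)$ and $\Delta(h)$ follow.

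A rational root must therefore lie in $\frac12\mathbf Z$, and by symmetry we may assume $\alpha\ge\frac12$. The roots of $T$ are not roots of $f_n$, since $B_j$ and $B_j(\frac12)$ are nonzero for even $j$. The identity $P_n(x+1)-P_n(x)=nx^{n-1}$ excludes the other integers in families I and II, and the other half-integers in family II. In family III it shows that $P_n(\alpha)\equiv B_n\not\equiv0\pmod 1$ at integers. Finally, if $n$ is even and $2\alpha$ is odd, the term $\alpha^n$ has smaller 2-adic valuation than every other term of $P_n(\alpha)$. ∎

A small example shows the main idea. We have

$$5B_{14}(x)\equiv-(x^5-x)^2\pmod5,$$

so $B_{14}(x)$ has two 5-adic roots near each of $0,1,2,3,4$, and four nonintegral roots. Kummer's congruence gives $B_{14}(z)/14\equiv B_2(z)/2$ at integers $z$, and $B_2(x)$ has no root modulo 5. Each cluster of two roots is therefore of Eisenstein type. Over $\mathbf Q_5$, then, $B_{14}(x)$ is the product of five irreducible quadratics and an irreducible quartic. We have learned this by looking at $B_2(x)$.

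**Lemma 2.** *Let $k$ and $n$ be indices and $p$ an odd prime, with $n\equiv k\pmod{p-1}$. Suppose that $n=ap^2+bp+c$ in base $p$, where*

$$a\le k<b<p-a.\tag{1}$$

*Put $2L=n-kp-ap(p-1)$. This is a positive integer prime to $p$, and the roots of $P_n$ in $\overline{\mathbf Q}_p$ are as follows.*

*(i) There are $2L$ "large" roots, of valuation $-1/(2L)$.*

*(ii) There are $ap(p-1)$ roots that lie in unramified extensions and have residues outside $\mathbf F_p$.*

*(iii) For each $z\in\{0,\ldots,p-1\}$ there are $k$ roots with residue $z$. If $z$ has multiplicity $\mu<k/2$ as a root of $P_k$ modulo $p$, then $k-\mu$ "outer" roots have $v_p(\alpha-z)=1/(k-\mu)$, and the $\mu$ remaining "inner" roots are closer to $z$.*

**Proof.** The digit sum is congruent to $k$ modulo $p-1$, so (1) forces $a+b+c=k+p-1$ and $k\le c\le p-2$. Thus $2L=(p-1-c)p+c$ is positive and prime to $p$.

By von Staudt–Clausen, $pP_n\in\mathbf Z_p[x]$ and $pP_n\equiv\sum_{z\in\mathbf F_p}(x+z)^n\pmod p$. Put $y=x^p-x$ and $w=x+z$. In characteristic $p$,

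$$w^n=(w+y+y^p)^a(w+y)^bw^c.$$

For $0\le j<2p-2$, the sum $\sum_z(x+z)^j$ is $-1$ if $j=p-1$ and is zero otherwise. Consequently

$$pP_n\equiv-y^kJ(1+y^{p-1}),\qquad J(v)=\sum_{i=0}^a\binom ai\binom b{k-i}v^i.$$

Modulo $p$ the polynomial $J$ has degree $a$, and $J(0)=\binom bk$ and $J(1)=\binom{a+b}k$ are nonzero. Its roots are simple, because $a<p$ and

$$v(1-v)J''+\bigl(b-k+1+(a+k-1)v\bigr)J'-akJ=0.$$

So $J(1+y^{p-1})$ has $ap(p-1)$ simple roots $x$, none of them in $\mathbf F_p$. Hensel's lemma gives (ii) and the first sentence of (iii). The leading coefficient of $pP_n$ is $p$, and its reduction has degree $n-2L$, so the Newton polygon gives (i).

Kummer's congruence and the formula $B_m(z)=B_m+m\sum_{0\le i<z}i^{m-1}$ yield

$$\frac{B_{n-j}(z)}{n-j}\equiv\frac{B_{k-j}(z)}{k-j}\pmod p\qquad(0\le j\le k-2),$$

and likewise $P_n(z)/n\equiv P_k(z)/k$. The numbers $(n-j)\binom nj$ and $(k-j)\binom kj$ are units, since $j<k\le c$. Thus for $j\le k-2$ the $j$th Taylor coefficient of $P_n$ at $z$ is congruent to a unit times that of $P_k$.

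The coefficient of $x^j$ in $pP_n(z+x)$ therefore has valuation at least 2 for $j<\mu$, exactly 1 for $j=\mu$, at least 1 for $\mu<j<k$, and 0 for $j=k$. Since $k/(k-\mu)<2$, the segment from $(\mu,1)$ to $(k,0)$ is an edge of the Newton polygon. ∎

The large roots form one conjugacy class over $\mathbf Q_p$, as do the outer roots near each $z$. Each such root generates a totally and tamely ramified extension.

Let $s(n)$ be the degree of $f_n$ minus the largest degree of an irreducible factor over $\mathbf Q$. We want to show that $s(n)=0$. For $p>k+1$, let $r(k,p)$ be the number of roots of $f_k$ in $\mathbf F_p$, counted with multiplicity. *This number is even*, since $f_k$ is a polynomial in $(x-\frac12)^2$.

Call a pair $(k,p)$ a *hit* for $n$ if $p-1$ divides $n-k$. Let $X$ be large, and put

$$\eta=\tfrac1{1000},\qquad Y_0=(\log X)^{4/9},\qquad \mathcal P=\{\,p\text{ prime}:2X^{1/2}<p\le X^{1/2+\eta}\,\}.$$

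**Lemma 3.** *Let $(k,p)$ be a hit for $n\sim X$, with $k\le2X^\eta$ and $p\in\mathcal P$, and put $r=r(k,p)$. Then $s(n)\le kp$. If $r+4<k/2$, then $s(n)$ is within $r+4$ of a multiple of $k$. If in addition $s(n)\le k/2$, then $s(n)\le r$.*

**Proof.** Condition (1) holds with $a=0$. There are $n-kp>n/2$ large roots, so they all belong to the largest irreducible factor. Its cofactor in $f_n$ has degree $s(n)\le kp$.

The multiplicities $\mu$ add up to $r+t\le r+4$. Suppose this is less than $k/2$. The roots of $T$ are rational, hence inner, so $f_n$ has exactly $r$ inner roots. The cofactor consists of some of these, together with some complete outer classes, each of size $k-\mu>k/2$. Both assertions follow. ∎

**Finding hits.** The product of two primes of $\mathcal P$ exceeds $X$, so the Chinese remainder theorem does not tell us how often two hits occur together. We use instead a theorem of Duke, Friedlander, and Iwaniec [8]: for any integer $l\ne0$ and any complex coefficients,

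$$\sum_{\substack{u\sim U,\ v\sim V\\ \gcd(u,v)=1}}\alpha_u\beta_v\,e(l\bar u/v)\ll_\varepsilon\|\alpha\|_2\|\beta\|_2\,(|l|+UV)^{3/8}(U+V)^{11/48+\varepsilon},\tag{2}$$

where $u\bar u\equiv1\pmod v$. The next lemma is a version of their application to determinant equations. Fix a smooth function $\psi$ with $0\le\psi\le1$, equal to 1 on $[1,2]$ and supported in $[\frac12,3]$. Put $I=\int\psi$.

**Lemma 4.** *Let $Q\ll X^{1/2+\eta}$, let $\alpha_q,\beta_q\ll1$, and let $k\ne k'$ be positive integers at most $2X^\eta$. Then*

$$\sum_{q,q'\le Q}\alpha_q\beta_{q'}\sum_{\substack{q\mid n-k\\ q'\mid n-k'}}\psi(n/X)=IX\sum_{\substack{q,q'\le Q\\ \gcd(q,q')\mid k-k'}}\frac{\alpha_q\beta_{q'}}{\operatorname{lcm}(q,q')}+O(X^{0.995}).$$

**Proof.** Put $m=n-k$ and $l=k'-k$. By the divisor bound, replacing $\psi(n/X)$ by $\psi(m/X)$ costs $O(X^{2\eta})$. Write $q=gu$ and $q'=gv$, where $\gcd(u,v)=1$. We must have $g\mid l$, and then the conditions say that $m\equiv lu\bar u\pmod{guv}$. Poisson summation turns the inner sum into

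$$\sum_j\frac X{guv}\,\hat\psi\Bigl(\frac{jX}{guv}\Bigr)\,e\Bigl(\frac{j(l/g)\bar u}v\Bigr).$$

The term $j=0$ is the main term, and the terms with $|j|>X^{3\eta}$ are negligible.

For the others, note that $y\hat\psi(\pm y)$ is a Schwartz function of $\log y$. It is therefore an absolutely convergent integral of the powers $y^{i\xi}$. Taking $y=|j|X/(guv)$ separates $u$ from $v$ and leaves a factor $1/|j|$. By (2), each dyadic range of $u$ and $v$ contributes $O(Q^{95/48+\varepsilon}/|j|)=O(X^{0.992}/|j|)$. Now sum over the ranges, over $j$, and over $g\mid l$. ∎

Given a fixed even modulus $W$ and a residue $\nu$ of the appropriate parity, write

$$\mathcal K=\{\,k\sim Y:k\equiv\nu\pmod W\,\},\qquad Y_0\le Y\le X^\eta.$$

We shall twice use the fact that, among $R$ consecutive integers, at most $R^2/g$ ordered pairs of distinct elements are congruent modulo $g$.

**Lemma 5.** *Let $\mathcal Q$ be a set of primes $p\le X^{1/2+\eta}$ with $p\equiv-1\pmod W$. Let $Z(n)$ count the hits for $n$ in $\mathcal K\times\mathcal Q$, and put $\bar Z=2|\mathcal K|\sum_{p\in\mathcal Q}1/(p-1)$. Then, summing over all indices $n\sim X$,*

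$$\sum(Z(n)-\bar Z)^2\ll XY\log^3X.$$

**Proof.** Insert the weight $\psi(n/X)$ and expand the square. The sum of the weights is $IX/2+O(1)$, and the weighted sum of $Z(n)$ is $IX\bar Z/2+O(YX^{1/2+\eta})$.

In the sum of $Z(n)^2$, the terms with $k=k'$ contribute at most $|\mathcal K|\sum_{m\le3X}\tau(m)^2\ll XY\log^3X$, where $\tau$ is the divisor function. For the other terms use Lemma 4. If $g=\gcd(p-1,p'-1)$, then $\gcd(g,W)=2$, so $g\mid k-k'$ for at most $2|\mathcal K|^2/g$ pairs $k\ne k'$. These terms therefore contribute at most $IX\bar Z^2/2+O(Y^2X^{0.995})$. The main terms cancel. ∎

This estimate is useless when $Y$ is as small as $Y_0$. The remedy, as in Erdős's work on the multiplication table, is to discard integers that have too many prime factors. Let $\lambda(m)$ count the primes $p\in\mathcal P$ with $p-1\mid m$. Call $m$ *typical* if $\Omega(m)\le2.01\log\log X$, where $\Omega$ counts prime factors with multiplicity.

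**Lemma 6.** *The sum of $\lambda(m)$ over atypical $m\le3X$ is $o(X)$. The sum of $\lambda(m)^2$ over typical $m\le3X$ is $O\bigl(X(\log X)^{0.4}\bigr)$.*

**Proof.** If $m=(p-1)h$ is atypical, then $\Omega(p-1)$ or $\Omega(h)$ exceeds $1.005\log\log X$. The normal orders of these quantities are $\log\log p$, by Erdős [9], and $\log\log h$, by Hardy and Ramanujan. Since $\sum_{\mathcal P}1/p\asymp1$, the first assertion follows.

Now let $j\in\{0,1,2\}$, let $a_1,\ldots,a_j\le X$ be distinct positive integers, and let $1\le U\le3X$. We claim that

$$\sum_{\substack{u\le2U\\ a_iu+1\in\mathcal P\ (1\le i\le j)}}2^{-\Omega(u)}\ll\frac{U(\log\log X)^{O(1)}}{(\log2U)^{j+1/2}}.\tag{3}$$

Select each prime $\ell\le U^{1/2}$ independently with probability $\frac12$. The probability that no selected prime divides $u$ is at least $2^{-\Omega(u)}$. The primality conditions exclude $j$ nonzero classes modulo $\ell$, unless $\ell$ divides some $a_i$ or $a_1-a_2$. Apply the upper-bound sieve, excluding the zero class as well for each selected prime. Averaging the resulting product over the selection gives (3).

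The terms $p=p'$ of $\sum\lambda(m)^2$ contribute $O(X)$. For $p\ne p'$ write $p-1=gu$, $p'-1=gv$, and $m=guvh$, with $\gcd(u,v)=1$. We sum $2^{-\Omega(m)}$ over dyadic ranges of sizes $G,U,V,H$, whose product is $\Pi\le3X$. Powers of $\log\log X$ will be suppressed.

If $G\ge X^{1/4}$, apply (3) with $j=2$ to $g$ and with $j=0$ to the other variables. This gives

$$\Pi(\log X)^{-5/2}(\log2U\,\log2V\,\log2H)^{-1/2}.$$

Otherwise $U,V\gg X^{1/4}$, and we use $j=1$ for $u$ and for $v$, obtaining

$$\Pi(\log X)^{-3}(\log2G\,\log2H)^{-1/2}.$$

In either case the ranges with a given $\Pi$ contribute $O(\Pi/\log X)$, so the total is $O(X/\log X)$. For typical $m$ we have $2^{\Omega(m)}\le(\log X)^{1.394}$, and the second assertion follows. ∎

The words *measure* and *mean* will refer to the probability distribution on the pairs under consideration that gives $(k,p)$ a weight proportional to $1/(p-1)$. We can now find hits in a set about which we know nothing except its measure.

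**Lemma 7.** *There is an absolute constant $C_0$ with the following property. Fix $w\ge4$ and $W=\operatorname{lcm}(1,\ldots,w)$. If $\mathcal G\subseteq\mathcal K\times\mathcal P$ has measure at least $\frac15$, then the proportion of $n\sim X$, $n\equiv\nu\pmod W$, having no hit in $\mathcal G$ is at most $C_0/w+o(1)$. This holds uniformly in $\mathcal G$ and in $Y_0\le Y\le X^\eta$.*

**Proof.** Write $\operatorname{lcm}(W,p-1)=Wj_p$. The conditions that $n\equiv\nu$ and that $(k,p)$ be a hit are together equivalent to $Wj_p\mid n-k$. For $n\equiv\nu$, let $Z(n)$ be the sum of $1/\gcd(W,p-1)$ over the hits in $\mathcal G$ for which $n-k$ is typical. Put $\bar Z=\sum_{\mathcal G}1/(p-1)\asymp|\mathcal K|$. By Lemma 6,

$$\sum_{n\equiv\nu}\psi(n/X)Z(n)=IX\bar Z/W+o(XY).$$

In the second moment, the terms with $k=k'$ contribute $O(XY(\log X)^{0.4})$. This is $o(XY^2)$, because $\frac49>0.4$. In the other terms we drop the condition of typicality and use Lemma 4. With $g=\gcd(j_p,j_{p'})$, they contribute at most

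$$\frac{IX}W\sum_{\substack{(k,p),(k',p')\in\mathcal G\\ k\ne k',\ Wg\mid k-k'}}\frac g{(p-1)(p'-1)}+o(XY^2).$$

The part of this sum with $g=1$ is at most $\bar Z^2$. If $g>1$, there are at most $|\mathcal K|^2/g$ choices of $k$ and $k'$. Moreover $p-1$ and $p'-1$ then share a prime power that does not divide $W$, and so exceeds $w$. The part with $g>1$ is therefore at most

$$|\mathcal K|^2\sum_{d>w}\biggl(\sum_{p\in\mathcal P,\ d\mid p-1}\frac1{p-1}\biggr)^2\ll|\mathcal K|^2\bigl(1/w+o(1)\bigr).$$

Here the inner sum is $O(1/\varphi(d))$ for $d\le X^{1/4}$, by Brun–Titchmarsh, and is trivially $O(\log X/d)$ for larger $d$. Chebyshev's inequality completes the proof. ∎

**Counting roots modulo $p$.** A hit is useful when $r(k,p)$ is small. Our first estimate is weak but holds in a long range; its proof adapts Gallagher's larger sieve [11]. Put

$$\epsilon(Y)=Y^{-\eta/2}+(\log Y/\log X)^{1/2}.$$

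**Lemma 8.** *For $Y_0\le Y\le X^\eta$, the mean of $r(k,p)+4$ over indices $k\sim Y$ and primes $p\in\mathcal P$ is $O(Y\epsilon(Y))$.*

**Proof.** Apply Lemma 5 with $W=2$, $\mathcal Q=\mathcal P$, and $k\sim X^\eta$. All but $O(X^{1-\eta/2})$ indices $n\sim X$ have a hit, and then $s(n)\le X^{0.6}$ by Lemma 3. So the mean of $s(n)$ is $O(X^{1-\eta/2})$. Using this with $Y$ in place of $X$, we see that the mean of $s(k)$ is $O(Y^{1-\eta/2})$.

It remains to bound the number $r_h(p)$ of roots of a largest irreducible factor $h$ of $f_k$. Take $h$ primitive, of degree $d\le2Y$. By Lemma 1 only $O(Y^2\log Y)$ primes divide $\Delta(h)$. Their contribution is negligible, and we omit them.

Let $1\le j\le d$ and $A=\lceil X^{1/j}\rceil$. Choose independently two random polynomials $U,V$ of degree less than $j$, with coefficients in $\{0,\ldots,A-1\}$. If $U\ne V$, the resultant of $h$ and $U-V$ is a nonzero integer of absolute value at most $(jA)^dM(h)^j$. Each root $z$ of $h$ in $\mathbf F_p$ lifts to a root in $\mathbf Z_p$, and it contributes a factor $p$ to this resultant whenever $U(z)\equiv V(z)$. The probability that $U\ne V$ and $U(z)\equiv V(z)$ is at least $1/p-A^{-j}\ge1/(2p)$. Hence

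$$\sum_pr_h(p)\frac{\log p}{2p}\le d\log(jA)+j\log M(h)\ll d\Bigl(\frac{\log X}j+j\log Y\Bigr).$$

With $j=\min\bigl(d,\lfloor(\log X/\log Y)^{1/2}\rfloor\bigr)$, the mean of $r_h(p)$ is $O\bigl(1+d(\log Y/\log X)^{1/2}\bigr)$. ∎

At the bottom of the range we can be precise. Kronecker observed that the mean number of roots modulo $p$ is the number of irreducible factors, a principle that also underlies the work of Breuillard and Varjú [3] on random polynomials. We need only an upper bound, so exceptional zeros do no harm.

**Lemma 9.** *Suppose that $k\sim Y_0$ and that $f_k$ has $\kappa$ irreducible factors, counted with multiplicity. Then the mean of $r(k,p)$ over $p\in\mathcal P$ is at most $(1+o(1))\kappa$, uniformly in $k$.*

**Proof.** We use the theorem of Thorner and Zaman [16, Theorem 1.4], for the trivial extension of a number field $K\ne\mathbf Q$ of degree $d$ and absolute discriminant $d_K$. It says that the number of prime ideals of norm at most $x$ is

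$$\bigl(\operatorname{Li}(x)-\theta_1\operatorname{Li}(x^{\beta_1})\bigr)(1+o(1)),$$

uniformly as $\log x/\log(d_Kd^d)\to\infty$. Here $\theta_1=1$ if $\zeta_K$ has an exceptional zero $\beta_1$, and $\theta_1=0$ otherwise.

Let $K$ be generated by a root of a primitive irreducible factor $h$ of $f_k$. By Lemma 1, $\log\Delta(h)$ and $\log(d_Kd^d)$ are $O(Y_0^2\log Y_0)$. This is $o(\log X)$, because $\frac49<\frac12$. So no prime of $\mathcal P$ divides $\Delta(h)$, and $r_h(p)$ is the number of prime ideals of norm $p$. Since $\operatorname{Li}(x^{\beta_1})$ is increasing, partial summation gives $\sum_{\mathcal P}r_h(p)/p\le\sum_{\mathcal P}1/p+o(1)$. Now sum over $h$. ∎

**The descent.** Lemma 3 says that $s(n)/k$ is nearly an integer for most hits. We cannot simply average over the possible values of $s(n)$, since there are too many. But neighboring indices share their hits: if $(k,p)$ is a hit for $n$, then $(k+2,p)$ is a hit for $n+2$. Large values of $s$ at many neighboring indices would force $\lambda$ to correlate with many nearly orthogonal functions.

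**Lemma 10.** *Fix an integer $K\ge4$ and put $\theta=2^{-K-4}$. For $(\log X)^{10}\le Y\le X^\eta$, the number of indices $n\sim X$ with $Y^2<s(n)\le Y^K$ is*

$$O\bigl(X\epsilon(Y)\bigr)+O_K\bigl(XY^{-\theta}\log^3X\bigr),$$

*where the first implied constant is absolute.*

**Proof.** Use Lemma 5 with $W=2$ and $\mathcal Q=\mathcal P$, so that $\bar Z\asymp Y$. We may discard the $O(XY^{-1}\log^3X)$ indices that have fewer than $\bar Z/2$ hits. Call a pair *bad* if $r(k,p)+4>Y/10$. Bad pairs have measure $O(\epsilon(Y))$ by Lemma 8, and each pair is a hit for $O(X/p)$ indices. So we may also discard the $O(X\epsilon(Y))$ indices that have more than $\bar Z/8$ bad hits.

Define $\phi_n(m)=e\bigl(s(n)/(n-m)\bigr)$ when $n-m\sim Y$, and $\phi_n(m)=0$ otherwise. If a hit is not bad, Lemma 3 gives $\operatorname{Re}e(s(n)/k)\ge\cos(\pi/5)>0.8$. Every remaining index therefore satisfies

$$\operatorname{Re}\sum_m\lambda(m)\phi_n(m)\gg Y.\tag{4}$$

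Suppose next that $s=s(n)$ and $s'=s(n')$ lie in $(Y^2,Y^K]$, and that $Y^{1-\theta}\le|n-n'|\le Y$. We claim that

$$\sum_m\phi_n(m)\overline{\phi_{n'}(m)}\ll_KY^{1-\theta}.\tag{5}$$

Assume $s\ge s'$, and choose $j$ with $Y^{j-1/2}<s\le Y^{j+1/2}$, so that $2\le j\le K$. The $j$th derivative of the phase is

$$\frac{j!\,s}{(n-m)^{j+1}}\bigl(1-\rho(m)\bigr),\qquad\rho(m)=\frac{s'}s\Bigl(\frac{n-m}{n'-m}\Bigr)^{j+1}.$$

The derivative of $\log\rho$ has constant sign and size $\gg Y^{-1-\theta}$. After removing an interval of length $O(Y^{1-\theta})$, we are left with at most two intervals on which $Y^{-2\theta}\ll|1-\rho|\ll_K1$.

Van der Corput's estimate [17, Theorems 5.9, 5.11, 5.13] says that if $\Lambda\le|\Phi^{(j)}|\le A\Lambda$ on an interval of length at most $Y$, and if $J=2^{j-1}$, then

$$\sum e(\Phi(m))\ll1+A^{2/J}Y\Lambda^{1/(2J-2)}+Y^{1-2/J}\Lambda^{-1/(2J-2)}.$$

Here $A\ll_KY^{2\theta}$ and $Y^{-3/2-2\theta}\ll_K\Lambda\ll_KY^{-1/2}$. The bound is thus $O_K(Y^{1+2\theta-1/(4J)})$. Since $1/(4J)\ge8\theta$, this proves (5).

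Let $\mathcal N$ consist of the remaining indices with $Y^2<s(n)\le Y^K$ in some interval of length $Y$. Their functions $\phi_n$ are supported in a common interval $\mathcal I$ of length $2Y$. Sum (4) over $\mathcal N$ and apply Cauchy's inequality, using (5) for distant pairs and the trivial bound for close ones. We obtain

$$|\mathcal N|^2Y^2\ll_K|\mathcal N|\,Y^{2-\theta}\sum_{m\in\mathcal I}\lambda(m)^2.$$

Thus $|\mathcal N|\ll_KY^{-\theta}\sum_{\mathcal I}\tau(m)^2$, and we finish by summing over the intervals. ∎

**Lemma 11.** *Almost all indices $n\sim X$ satisfy $s(n)\le Y_0/2$.*

**Proof.** Fix $0<\delta\le\eta$. Apply Lemma 10 first with $Y=X^\delta$ and $K=\lceil2/\delta\rceil$. Then apply it with $K=4$ and $Y=X^{\delta/2},X^{\delta/4},\ldots$, as long as $Y\ge(\log X)^{1000}$. There are $O(\log\log X)$ steps. The terms $(\log Y/\log X)^{1/2}$ add up to $O(\sqrt\delta)$, and the other relative errors add up to $o(1)$. Since $\delta$ is arbitrary, $s(n)\le(\log X)^{4000}$ for almost all $n$.

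Now put $R=(\log X)^{\eta/5}$ and $Y=Y_0R^i$, for a fixed $i\ge1$. Then $\epsilon(Y)=o(1/R)$. By Lemma 8, the pairs with $r(k,p)+4\le Y/(2R)$ have measure $1-o(1)$, even when $k$ is restricted to a class modulo a fixed $W$. By Lemma 7, in which $w$ is arbitrary, almost all $n$ have such a hit. For them, $s(n)\le Y/2$ implies $s(n)\le Y/(2R)$, by Lemma 3. Use this for $i=20000/\eta,\ldots,2,1$. ∎

To go further we seem to need the irreducibility of $f_k$ in order to prove that of $f_n$. The argument is not circular, however, because Lemma 9 counts factors while Lemma 3 bounds their degrees, and every factor has degree at least 2.

**Lemma 12.** *Almost all indices satisfy $s(n)\le2$.*

**Proof.** Fix $w>\max(4,200C_0)$ and a class $\nu$ of indices modulo $W=\operatorname{lcm}(1,\ldots,w)$. Let $S(X)$ be the least even number $S\ge2$ such that $s(n)\le S$ for a proportion at least $1-2C_0/w$ of the $n\sim X$ in this class. We shall show that, for all $X$ beyond some $X_1$,

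$$S(X)\le\max\bigl(2,\,S(Y_0)-2\bigr).\tag{6}$$

Put $S=\max(4,S(Y_0))$. Lemma 11, applied with $Y_0$ in place of $X$, shows that $S\le Y_0/10$. At least 99 percent of the $k\sim Y_0$ in our class have $s(k)\le S$. For these $k$, the polynomial $f_k$ has at most $1+S/2\le3S/4$ irreducible factors, since it has no linear factor. By Lemma 9, the primes with $r(k,p)\ge S$ then have measure at most $\frac34+o(1)$.

Since $r(k,p)$ is even, the pairs with $r(k,p)\le S-2$ have measure greater than $\frac15$. Lemmas 7, 11, and 3 now give $s(n)\le S-2$, except for a proportion $C_0/w+o(1)$ of the class. This proves (6).

Iterate the map $X\mapsto(\log X)^{4/9}$ until the value first falls below $X_1$. At that point $S$ is at most $2X_1+2$. The number of iterations tends to infinity with $X$, so (6) implies that $S(X)=2$ for all large $X$. This holds in every class, and $w$ is arbitrarily large. ∎

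**Quadratic factors.** We are left with factors of the kind that occur in $\Sigma x^9$ and $\Sigma x^{10}$. They can be handled by the method that Linnik used for quadratic nonresidues.

**Lemma 13.** *The indices with $s(n)=2$ have density zero.*

**Proof.** Let $n\sim X$ and $s(n)=2$. The quadratic factor is irreducible and invariant under $x\mapsto1-x$, so it has a root $\alpha=\frac12+\frac16\sqrt E$ with $E$ rational and not a square. The valuations of $\alpha$ lie in $\frac12\mathbf Z$, so Lemma 1 shows that $6\alpha$ is an algebraic integer. Thus $E\in\mathbf Z$ and $E\ll X^2$.

For even $j$ the sign of $B_j(\frac12)$ is $(-1)^{j/2}$, and for even $n$ the sign of $-B_n$ is $(-1)^{n/2}$. Expanding about $\frac12$ therefore gives $i^{-n}P_n(\frac12+iy)>0$ for $y>0$. Hence $E>0$.

We first show that *each $E$ arises from only $O(\log X)$ indices $n\sim X$.* We have

$$0=P_n(\alpha)=P_n(\{\alpha\})+n\sum_{1\le j\le\alpha}(\alpha-j)^{n-1}.$$

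The Fourier series of $B_n(x)$ gives

$$|P_n(\{\alpha\})|=2\,n!\,(2\pi)^{-n}\bigl(|\omega|+O(2^{-n})\bigr),$$

where $\omega$ is $1-\cos2\pi\alpha$, $\sin2\pi\alpha$, or $\cos2\pi\alpha$ in the three families. The distance from $4\alpha$ to the nearest integer is $\gg1/X$, because $E$ is not a square. So $X^{-2}\ll|\omega|\le2$. It follows that $\alpha>1$ and $(\alpha-1)^{n-1}=X^{O(1)}n!/(2\pi)^n$. Stirling's formula yields $n=2\pi e\alpha+O(\log X)$, as required.

Now fix a small $\delta>0$, and consider the indices in $(X,(1+\delta)X]$. Let $\mathcal R$ be the set of primes between $(1+\delta)\sqrt X$ and $(1+\delta)^2\sqrt X$. For $p\in\mathcal R$, the digits of $n$ satisfy $a=0$ and $b\ge(1-5\delta)p$. Let $k$ be the remainder of $n$ modulo $p-1$. If $5\le k<(1-5\delta)p$, Lemma 2 shows that the residue of $\alpha$ lies in $\mathbf F_p$, so $E$ is a square modulo $p$.

For each $p$ this condition on $k$ fails for a proportion $O(\delta)$ of the indices. Apart from a proportion $O(\delta)$, therefore, every index satisfies it for at least three quarters of the primes. Only $O(1)$ of these primes divide $E$. So for such an index with $s(n)=2$, the primitive character $\chi$ of $\mathbf Q(\sqrt E)$ has

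$$\sum_{p\in\mathcal R}\chi(p)\ge|\mathcal R|/3.$$

The conductor is $O(X^2)$, and the eighth power of this sum is a character sum of length $O(X^4)$. The large sieve shows that there are $O(X^4|\mathcal R|^{-8})=O_\delta(\log^8X)$ such characters. By Siegel–Walfisz each has conductor greater than $(\log X)^{20}$, so each belongs to $O(X/\log^{10}X)$ values of $E$. These account for $O_\delta(X/\log X)$ indices. The upper density in question is thus $O(\delta)$, for every $\delta$. ∎

Since $s(n)=1$ is impossible by Lemma 1, Lemmas 12 and 13 establish our first result.

**Theorem.** *In each of the three families, $f_n$ is irreducible over $\mathbf Q$ for almost all $n$.*

**The Galois group.** We may now assume that $f_n$ is irreducible. Let $G\le C_2\wr S_D$ be its Galois group. An element of $C_2\wr S_D$ that preserves every couple will be called a *flip* of the couples whose members it interchanges.

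Call $(k,p)$ *clean* if $f_k$ modulo $p$ is separable and prime to $T$. When $f_k$ is irreducible, Lemma 1 shows that only $O(k^2\log k)$ primes fail this test.

In what follows we use Lemma 5 with $Y=X^\eta$. The set $\mathcal Q$ will consist of the primes $p\equiv-1\pmod W$ in $\mathcal P$, or in a range $p\sim H$ with $X^{1/10}\le H\le X^{1/2}$. Then $\bar Z\gg_WY/\log X$, and the unclean pairs have measure $o(1)$ by the theorem just proved. Consequently

$$\text{almost all $n$ have $(1+o(1))\bar Z$ hits, of which only $o(\bar Z)$ are unclean.}\tag{7}$$

Consider a clean hit that satisfies (1). All the multiplicities $\mu$ are at most 2, and the inner roots lie in $\mathbf Q_p$. The inertia group is therefore tame. A generator $\gamma$ permutes the large roots cyclically, permutes each outer class cyclically, and fixes the other roots.

On the $2D$ roots, $\gamma$ has $1+ap(p-1)+p+r(k,p)$ cycles. This number is even, so *$\gamma$ is an even permutation of the roots*. On the $D$ couples it has one cycle of length $L$, and $ap(p-1)/2$ fixed points from part (ii) of Lemma 2. It also has

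$$\xi(k,p)=\bigl(p+1+r(k,p)\bigr)/2$$

further cycles, each of length at most $k$.

**Lemma 14.** *For almost all $n$, the image of $G$ in $S_D$ contains $A_D$.*

**Proof.** Fix $w\ge4$ and $W=\operatorname{lcm}(1,\ldots,w)$. Take $k\equiv2-t$ and $p\equiv-1\pmod W$, with $p\in\mathcal P$. Then $\bar Z\asymp|\mathcal K|/\varphi(W)$. The number $D-L=(kp-t)/2$ is congruent to $-1$ modulo $W/2$, so it has no prime factor up to $w$.

Let us count the hits, for all $n\sim X$ together, in which a prime $\ell>w$ divides both $n-t$ and $kp-t$. Suppose first that $\ell\le2Y$. Given $p$, there are at most $|\mathcal K|/\ell+1$ choices of $k$. There are then $O(X/(p\ell))$ choices of $n$ if $\ell\nmid p-1$, and $O(X/p)$ choices if $\ell\mid p-1$. By Brun–Titchmarsh the total is

$$\ll\sum_{w<\ell\le2Y}\Bigl(\frac{|\mathcal K|}\ell+1\Bigr)\frac X{\varphi(W)\ell}\ll\bigl(1/w+o(1)\bigr)X\bar Z.$$

Only $O(1)$ primes $\ell>2Y$ divide $kp-t$. None of them divides $p-1$, since it would then divide $k-t$. So these primes contribute $o(X\bar Z)$. By (7), all but a proportion $O(1/w)+o(1)$ of the indices have a clean hit with $\gcd(D,L)=1$.

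For such an index, suppose that $G$ preserves a system of blocks of couples, each of size $d$ with $1<d<D$. Since $d\nmid L$, some block meets both the long cycle of $\gamma$ and a short cycle. Its orbit under $\gamma$ consists of $m\le k$ blocks, where $m\mid L$. These blocks cover the long cycle, so $d\ge L/k>D-L$, and there is no room for another block. Thus $m=D/d>1$ divides both $D$ and $L$, a contradiction.

Hence $G$ is primitive on the couples for almost all $n$. Cameron, Neumann, and Teague [5] proved that, for all $D$ outside a set of density zero, the only primitive groups of degree $D$ are $A_D$ and $S_D$. ∎

**Lemma 15.** *For almost all $n$, the group $G$ contains every flip of an even number of couples.*

**Proof.** Let $W$ be a large fixed power of 2, and suppose that $n\not\equiv0,-1,-2\pmod W$. By (7), applied to each class, almost all such $n$ have a clean hit with $p\in\mathcal P$, $p\equiv-1$, and $k\equiv-n\pmod W$. Then $W$ divides $2L=n-kp$, but it divides none of $k$, $k-1$, $k-2$. So some odd multiple of $L$ is divisible by the lengths of all the short cycles of roots.

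The corresponding power of $\gamma$ moves only the large roots. On them it agrees with $\alpha\mapsto1-\alpha$, because only one involution commutes with a full cycle of even length. It is therefore a flip of exactly $L$ couples, where $0<L<D$.

By Lemma 14 we can conjugate it by an element that induces a 3-cycle involving both flipped and unflipped couples. The product of the flip and its conjugate flips exactly two couples. The conjugates of this product generate all the even flips. ∎

Two signs remain to be determined. The first one is the reason for allowing a third digit in Lemma 2.

**Lemma 16.** *For almost all $n$, some element of $G$ is even on the roots and odd on the couples.*

**Proof.** Take $W=4$ and $p\sim H=X^{1/2-\eta/4}$, so that $a=\lfloor n/p^2\rfloor<k$. For a clean hit satisfying (1), the sign of $\gamma$ on the couples is $(-1)^{D+1+a+\xi(k,p)}$. We shall show that $a+\xi$ takes both parities.

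Given $j\in\{1,2\}$ and coefficients with $|\omega(k,p)|\le1$, put

$$V(n)=\sum_{\text{hits}}\omega(k,p)\,e\bigl(jn/(2p^2)\bigr).$$

Consider two pairs, and let $g=\gcd(p-1,p'-1)\ge2$. They can be hits for the same $n$ only if $g\mid k-k'$, which leaves $O(Y^2/g+Y)$ choices of $k,k'$. The common $n\sim X$ then form a progression with difference $q=(p-1)(p'-1)/g$ and $O(gX/H^2)$ terms.

Their contribution to $\sum|V(n)|^2$ is a geometric sum with ratio $e(\vartheta)$, where $\vartheta=\frac12jq(p^{-2}-p'^{-2})$. Since $|p-p'|/(gH)\ll|\vartheta|\le\frac34$, this sum is also $O(gH/|p-p'|)$ when $p\ne p'$. Using $\sum_{p,p'}g\ll H^2\log X$, we find

$$\sum_{n\sim X}|V(n)|^2\ll Y^2H^2\log X+XY\log X=o(X\bar Z^2).$$

Take $j=2$ and $\omega=1$, and then $j=1$ and $\omega=(-1)^\xi$. It follows that, for almost all $n$,

$$\sum_{\text{hits}}\sin^2(\pi n/p^2)=\bigl(\tfrac12+o(1)\bigr)\bar Z,\qquad\sum_{\text{hits}}(-1)^\xi\sin(\pi n/p^2)=o(\bar Z).$$

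The unclean hits can be omitted from both sums, by (7). So can the hits that violate (1), since their sines are $O(Y/H)$. A remaining term of the second sum equals $(-1)^{a+\xi}|\sin(\pi n/p^2)|$. If these terms all had the same sign, the second sum would be at least as large as the first in absolute value. ∎

**Lemma 17.** *For almost all $n$, some element of $G$ is odd on the roots.*

**Proof.** Choose one root $\alpha_i$ from each couple. An element of $G$ multiplies $\prod(\alpha_i-\frac12)$ by its sign on the roots. So we must show that $(-1)^Df_n(\frac12)$ is not a rational square. In the three families, $f_n(\frac12)$ equals

$$16(2^{1-n}-2)B_n,\qquad-4n(2^{2-n}-1)B_{n-1},\qquad(2^{1-n}-1)B_n.$$

Put $u(n)=n(n-1)$ in family II, and $u(n)=n$ otherwise. Take $W=4$ and $p\sim H=X^{1/10}$. For every hit, Kummer's congruence gives

$$f_n(\tfrac12)\equiv u(n)f_k(\tfrac12)/u(k)\pmod p.$$

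If the hit is clean, then $f_k(\frac12)$ is a unit, since a root at $\frac12$ would be multiple.

Let $V(n)$ be the sum of the Legendre symbols $\bigl(\frac{f_n(1/2)}p\bigr)$ over the clean hits, and expand $\sum_{n\sim X}V(n)^2$. The terms with $p=p'$ have $k=k'$ and contribute $O(XY)$. If $p\ne p'$, the numbers $p$, $p'$, and $\operatorname{lcm}(p-1,p'-1)$ are pairwise coprime. The complete sum of $\bigl(\frac{u(n)}p\bigr)$ modulo $p$ is $0$ or $-1$, so each such choice of two pairs contributes $O(X/H^3+H^2)$. The total is $O(XY+XY^2/H)$. Hence $V(n)=o(\bar Z)$ for almost all $n$.

But if $(-1)^Df_n(\frac12)$ is a square, all terms of $V(n)$ equal $(-1)^D$, except for the $O(1)$ terms with $p\mid u(n)$. By (7), this can happen for only $o(X)$ indices. ∎

**Theorem.** *In each of the three families, the Galois group of $f_n$ is $C_2\wr S_D$ for almost all $n$. In particular, for all $m$ outside a set of density zero, Faulhaber's polynomial $F_m$ is irreducible over $\mathbf Q$ and its Galois group is the symmetric group of degree $\lfloor m/2\rfloor-1$.*

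**Proof.** By Lemma 15, $G$ contains the even flips. The quotient of $C_2\wr S_D$ by this subgroup is $C_2\times S_D$, where the first coordinate is the sign on the roots. Taking commutators and using Lemma 14, we see that the image of $G$ contains $1\times A_D$. Lemma 16 enlarges this to $1\times S_D$, and Lemma 17 gives the whole group. In families I and II the roots of $F_{n-1}$ correspond to the couples, which proves the last statement. ∎

Thus, for almost every $m$, no root of $\Sigma x^m$ other than $0$, $-1$, or $-\frac12$ can be expressed by radicals.

The proof does not show that there are only finitely many exceptions, and the iteration in Lemma 12 gives no useful rate at which their proportion tends to zero. The classification of finite simple groups enters only through [5]; the irreducibility theorem does not depend on it.

## References

[1] A. Adelberg, "On the degrees of irreducible factors of higher order Bernoulli polynomials," *Acta Arithmetica* **62** (1992), 329–342.

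[2] Yu. F. Bilu, B. Brindza, P. Kirschenhofer, Á. Pintér, and R. F. Tichy, "Diophantine equations and Bernoulli polynomials," *Compositio Mathematica* **131** (2002), 173–188.

[3] E. Breuillard and P. P. Varjú, "Irreducibility of random polynomials of large degree," *Acta Mathematica* **223** (2019), 195–249.

[4] J. Brillhart, "On the Euler and Bernoulli polynomials," *Journal für die reine und angewandte Mathematik* **234** (1969), 45–64.

[5] P. J. Cameron, P. M. Neumann, and D. N. Teague, "On the degrees of primitive permutation groups," *Mathematische Zeitschrift* **180** (1982), 141–149.

[6] L. Carlitz, "Note on irreducibility of the Bernoulli and Euler polynomials," *Duke Mathematical Journal* **19** (1952), 475–481.

[7] K. Dilcher, "On multiple zeros of Bernoulli polynomials," *Acta Arithmetica* **134** (2008), 149–155.

[8] W. Duke, J. Friedlander, and H. Iwaniec, "Bilinear forms with Kloosterman fractions," *Inventiones Mathematicae* **128** (1997), 23–43.

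[9] P. Erdős, "On the normal number of prime factors of $p-1$ and some related problems concerning Euler's $\phi$-function," *Quarterly Journal of Mathematics* **6** (1935), 205–213.

[10] P. Erdős and S. S. Wagstaff, Jr., "The fractional parts of the Bernoulli numbers," *Illinois Journal of Mathematics* **24** (1980), 104–112.

[11] P. X. Gallagher, "A larger sieve," *Acta Arithmetica* **18** (1971), 77–81.

[12] H. Iwaniec and E. Kowalski, *Analytic Number Theory* (Providence: American Mathematical Society, 2004).

[13] N. Kimura, "On the degree of an irreducible factor of the Bernoulli polynomials," *Acta Arithmetica* **50** (1988), 243–249.

[14] D. E. Knuth, "Johann Faulhaber and sums of powers," *Mathematics of Computation* **61** (1993), 277–294.

[15] P. J. McCarthy, "Irreducibility of certain Bernoulli polynomials," *American Mathematical Monthly* **68** (1961), 352–353.

[16] J. Thorner and A. Zaman, "A unified and improved Chebotarev density theorem," *Algebra & Number Theory* **13** (2019), 1039–1068.

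[17] E. C. Titchmarsh, *The Theory of the Riemann Zeta-Function*, second edition, revised by D. R. Heath-Brown (Oxford: Clarendon Press, 1986).
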